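# Separation profiles of hyperbolic groups determine conformal dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a hyperbolic group that is not virtually free, and let $Q$ be the Ahlfors regular conformal dimension of its boundary. We prove that the separation profile of $G$ is $r^{1-1/Q+o(1)}$, and we find the exponent of every $L^p$-Poincaré profile of $G$, $p<\infty$. Hence conformal dimension is monotone under coarse embeddings of hyperbolic groups, and in particular under passing to arbitrary hyperbolic subgroups. We also prove that the critical exponent of the Poincaré profiles equals the conformal dimension for the cone over every compact Ahlfors regular space of conformal dimension at least one. These results answer questions of Hume–Mackay–Tessera and Hume–Mackay. Finally, we prove Kleiner's conjecture that conformal dimension equals equivariant conformal dimension.

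## 1. Introduction

Let $X$ be a graph of bounded degree. Its *separation profile* [BST] $\operatorname{sep}_X(r)$ is the least $s$ such that from every subgraph $\Gamma$ with $\#\Gamma\le r$ vertices one can delete at most $s$ vertices and leave components of size at most $\#\Gamma/2$.

Hume, Mackay and Tessera [HMT1] introduced the *Poincaré profiles*
$$\Lambda^p_X(r)=\sup_{\#\Gamma\le r}\#\Gamma\cdot h^p(\Gamma),\qquad h^p(\Gamma)=\inf\Big\{\frac{\|\nabla\varphi\|_p}{\|\varphi\|_p}:\ \sum\varphi=0,\ \varphi\ne0\Big\},$$
where $\nabla\varphi(x)=\max_{y\sim x}|\varphi(x)-\varphi(y)|$. These profiles are monotone under *regular maps*, that is, Lipschitz maps with fibres of bounded cardinality. Coarse embeddings and inclusions of finitely generated subgroups are regular. The *critical exponent* $p_\Lambda(X)$ is the infimum of those $p\ge1$ with $\Lambda^p_X(r)=O(r^{1-1/p})$.

The *conformal dimension* $\operatorname{Confdim}Z$ of a compact metric space is the infimum of the dimensions of Ahlfors regular spaces quasisymmetric to $Z$. In [HMT1], the relation between $p_\Lambda(G)$ and $\operatorname{Confdim}\partial G$ is called "one of the most intriguing aspects of these profiles". Three problems have been posed in this connection.

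1. For which $Z$ is the critical exponent of the hyperbolic cone over $Z$ equal to $\operatorname{Confdim}Z$? Is this so for all boundaries of hyperbolic groups? ([HMT2, Question 8.6], [HM, Question 1.4].)
2. Is conformal dimension monotone under regular maps between hyperbolic groups? ([HM, Question 1.5].) Such maps need not extend to the boundary.
3. Is $\operatorname{Confdim}\partial G$ equal to the *equivariant conformal dimension*, which governs the upper bounds of [HMT1]? This is the infimum of the Hausdorff dimensions of visual metrics on $\partial Y$, over geometric actions of $G$ on geodesic spaces $Y$. Equality was conjectured by Kleiner [Ka, Problem 61].

### Previous results

Write $Q$ for the conformal dimension.

- The profiles of rank-one symmetric spaces and Bourdon's buildings were computed in [HMT1], extending [BST].
- The inequality $p_\Lambda\le Q$ holds whenever $Q\ge1$ [HMT2].
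- Hume and Mackay [HM] obtained equality for groups that attain their conformal dimension (using [BK1]), for products $Z\times[0,1]$, and for certain Heintze groups.
- For a hyperbolic group with $Q>1$ and virtually no 2-torsion, they proved that separation is at least $r^\alpha$ for some $\alpha>0$; see also [BGT]. The exponents given by their round tree method are below $1/2$.
- Pansu [Pa] showed that under a coarse embedding of hyperbolic groups, an $L^p$-cohomological exponent of the source is at most the conformal dimension of the target. That exponent can be smaller than the conformal dimension of the source.

### New results

We solve all three problems. The main theorem also determines the exponent of the separation profile.

**Theorem A.** *Let $G$ be a hyperbolic group that is not virtually free, and let $Q=\operatorname{Confdim}\partial G$. Then*
$$\lim_{r\to\infty}\frac{\log\operatorname{sep}_G(r)}{\log r}=1-\frac1Q,\qquad \lim_{r\to\infty}\frac{\log\Lambda^p_G(r)}{\log r}=1-\frac1{\max\{p,Q\}}\quad(1\le p<\infty).$$

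Subpolynomial corrections do occur: surface groups have $Q=1$ and logarithmic separation. In the next statement, virtually free groups, including elementary ones, have conformal dimension $0$.

**Corollary B.** *If there is a regular map $G\to H$ between hyperbolic groups, then $\operatorname{Confdim}\partial G\le\operatorname{Confdim}\partial H$. This applies to coarse embeddings, and to every hyperbolic subgroup $G\le H$, however distorted.*

**Theorem C.** *Let $Z$ be a compact Ahlfors regular space with $Q=\operatorname{Confdim}Z\ge1$, and let $X$ be its hyperbolic cone. For each $1\le p<Q$ there is $\varepsilon>0$ such that $\Lambda_X^p(r)\ge r^{1-1/p+\varepsilon}$ for all large $r$. Consequently $p_\Lambda(X)=Q$.*

**Theorem D.** *The equivariant conformal dimension of a non-elementary hyperbolic group $G$ equals $\operatorname{Confdim}\partial G$.*

### Method

For $p<Q$ we construct a random connected set in the boundary whose probabilities of hitting balls are $\ell^{p'}$-summable over all locations and scales (§3). A stopping rule turns it into a random connected subgraph with small support and small congestion (§4).

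For Theorem A this subgraph must also join two nearly independent random vertices. We arrange this by viewing the random set from a random group element close to it. The key estimate is that this change of base point nearly preserves the $\ell^{p'}$ bound (§5).

Several ideas have precedents. Section 3 elaborates the submultiplicativity of combinatorial modulus [BoK, Ca]; multiscale weights are also converted to single-scale weights in [EB]. Using the group action to spread a curve family goes back to [BK1]. The count of factorisations in §5 is the one behind the rapid decay property. The graphs in §7 are modelled on the round tree argument of [HM]. Section 8 is an equivariant version of the construction of metrics from weights in [Ca]; an analogue for self-similar groups is in [Ne].

## 2. Preliminaries

We write $a\lesssim b$ for $a\le Cb$, and $p'=p/(p-1)$. Constants may depend on the space, the group and the exponents, but not on scale parameters. Balls in $Z$ are open. A set is *$\eta$-connected* if any two of its points are joined within it by a finite sequence with steps at most $\eta$. Points of random compact sets are always chosen measurably, using the Kuratowski–Ryll-Nardzewski theorem.

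### Profiles

Compare profiles by $f\preceq g$ if $f(r)\le Cg(Cr+C)+C$. We use the following facts.

**(P1)** [BST, HMT1] The profiles are $\preceq$-monotone under regular maps. The profiles $\Lambda^1$ and $\operatorname{sep}$ are equivalent, and $\Lambda^p\preceq\Lambda^q$ for $p\le q<\infty$. A non-elementary hyperbolic group has $\Lambda^p\succeq r^{1-1/p}$.

**(P2)** [HMT2, Theorem 5.16] If $Z$ is compact and Ahlfors regular and $q>\operatorname{Confdim}Z\ge1$, then its cone has $\Lambda^q\preceq r^{1-1/q}$.

### The cone

Let $(Z,d)$ be compact and Ahlfors $D$-regular, scaled to have diameter $1/2$. Choose nested maximal $2^{-k}$-separated sets $N_k$ for $k\ge0$. Put $V_k=N_k\times\{k\}$ and $V=\bigcup_kV_k$. For $v=(z,k)$ write
$$z_v=z,\qquad |v|=k,\qquad r_v=2^{-k},\qquad \lambda B_v=B(z_v,\lambda r_v).$$
We call $|v|$ the *level* of $v$. Join distinct $v,w$ if their levels differ by at most one and $d(z_v,z_w)\le2(r_v+r_w)$. The resulting bounded degree graph $X$ is a standard model of the hyperbolic cone, up to quasi-isometry [BS, BP].

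For $\xi\in Z$, let $v_k(\xi)$ be the first vertex of $V_k$, in a fixed order, whose ball contains $\xi$. These vertices form a path, the *vertical ray* of $\xi$.

We repeatedly use the doubling property: a set of diameter at most $\lambda2^{-k}$ meets at most $C(\lambda)$ of the balls $\lambda B_v$ with $v\in V_k$.

The *hitting function* of a random compact set $K\subset Z$ is
$$f_K(v)=\mathbb P(K\cap B_v\ne\emptyset).$$
By doubling, for fixed $\lambda,s\ge1$,
$$\sum_{v\in V_k}\mathbb P(K\cap\lambda B_v\ne\emptyset)^s\lesssim\sum_{v\in V_k}f_K(v)^s.\tag{1}$$

### Modulus

Let $\mathcal P(v,j)$ be the family of finite sequences in $N_{|v|+j}$, called *chains*, that have steps at most $4\cdot2^{-|v|-j}$, start in $B_v$, and end outside $2B_v$. A function $\rho\ge0$ on $N_{|v|+j}$ is *admissible* if its sum over the set of points of each chain is at least $1$. Put
$$M_q(j)=\sup_{v\in V}\ \min\{\|\rho\|_q^q:\rho\text{ admissible for }\mathcal P(v,j)\}.$$
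This is finite by doubling. For $j\ge2$, a chain stopped on first leaving $2B_v$ lies in $3B_v$. So minimisers are supported in $3B_v$.

We need one direction of the theorem of Carrasco Piaggio and Keith–Kleiner.

**(M)** [Ca, Theorem 1.3] If $M_q(j)\to0$ as $j\to\infty$, then $\operatorname{Confdim}Z\le q$.

See [Mu, §1] for a formulation with free parameters $a,\lambda,L$. The paths used there for $a=\lambda=L=2$ are among our chains.

## 3. Random connected sets below the conformal dimension

Let $\mathcal K(v,J)$ be the finite family of subsets of $N_{|v|+J}\cap4B_v$ that are $4\cdot2^{-|v|-J}$-connected and have diameter at least $r_v/2$.

**Proposition 1.** *Let $1<p<\operatorname{Confdim}Z$. There is a constant $C$ such that, for every $J\ge2$, there are $v\in V$ and a random element $K$ of $\mathcal K(v,J)$ with*
$$\sum_{|v|\le|w|\le|v|+J}f_K(w)^{p'}\le C.$$

The proof needs annuli with small overlap. For $i=1,2$ put
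$$A_i(w)=\{x\in Z:\ |d(x,z_w)-20ir_w|\le5r_w\}.$$

**Lemma 2.** *For every finite $E\subset V$ one can choose $i(w)\in\{1,2\}$ for $w\in E$ so that each point lies in at most $C\log(1+\#E)$ of the sets $A_{i(w)}(w)$.*

*Proof.* Let $\mu$ be counting measure on $\{z_w:w\in E\}$. The two sets $\{x:|d(x,z_w)-20ir_w|<10r_w\}$ are disjoint subsets of $50B_w\setminus\{z_w\}$. Let $i(w)$ index one of smaller measure.

If $x\in A_{i(w)}(w)$, that set contains $B(x,r_w)$, while $50B_w\subset B(x,2^7r_w)$. Hence
$$1+\mu(B(x,2^7r_w))\ge2\big(1+\mu(B(x,r_w))\big).$$
The function $k\mapsto\log_2(1+\mu(B(x,2^{-k})))$ on $\mathbb Z$ is monotone, with values in $[0,\log_2(1+\#E)]$. So the inequality holds for at most $7\log_2(1+\#E)$ levels $|w|$. Each level contributes boundedly many $w$. ∎

*Proof of Proposition 1.* Fix $q$ with $p<q<\operatorname{Confdim}Z$. Let $\varepsilon>0$ be small in terms of $Z,p,q$. Suppose the conclusion fails for $C=\varepsilon^{-p'}$ and some $J$. We show that
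$$M_q(j)\le\tfrac12M^*\quad\text{for all }j\ge J+2,\qquad\text{where }M^*=\max_{j-J\le i<j}M_q(i).\tag{2}$$
Then $M_q(j)\to0$, contradicting (M).

Fix $v$ and $j\ge J+2$, and put $m=|v|+J$. Let $W$ be the finite set of $w$ with $|v|\le|w|\le m$ and $B_w\cap4B_v\neq\emptyset$. The hitting functions of random elements of $\mathcal K(v,J)$ form a compact convex subset of $\mathbb R^W$. By assumption it misses the $\ell^{p'}$ ball of radius $1/\varepsilon$. By Hahn–Banach there is $\sigma\ge0$ on $W$ with
$$\|\sigma\|_p\le\varepsilon,\qquad\sum_{w:\,B_w\cap K\ne\emptyset}\sigma(w)\ge1\quad\text{for all }K\in\mathcal K(v,J).$$
If the family is empty, take $\sigma=0$.

Let $\gamma\in\mathcal P(v,j)$ be stopped on first leaving $2B_v$. Then $\gamma\subset3B_v$, its diameter exceeds $r_v$, and its steps are at most $2^{-m}$. So $\{z_{v_m(x)}:x\in\gamma\}$ belongs to $\mathcal K(v,J)$. If $B_w$ meets this set and $w\in W$, then $2B_w$ meets $\gamma$.

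Put $W'=\{w\in W:|w|\ge|v|+7\}$. Since $\#(W\setminus W')$ is bounded, for small $\varepsilon$ we get
$$\sum_{w\in W':\,2B_w\cap\gamma\neq\emptyset}\sigma(w)\ge\tfrac12.\tag{3}$$

For integers $t\ge0$ let
$$E_t=\{w\in W':2^{-t-1}\varepsilon<\sigma(w)\le2^{-t}\varepsilon\}.$$
Then $\#E_t\le2^{(t+1)p}$. Apply Lemma 2 to each $E_t$.

For $w\in E_t$, consider the boundedly many $u\in V_{|w|}$ with $|d(z_u,z_w)-20i(w)r_w|\le2r_w$. Let $\rho_w$ be the sum, over these $u$, of minimisers for $\mathcal P(u,|v|+j-|w|)$. It is a function on $N_{|v|+j}$ supported in $A_{i(w)}(w)$, and $\|\rho_w\|_q^q\lesssim M^*$.

Suppose $\gamma$ meets $2B_w$. Its diameter exceeds $128r_w$ and its steps are at most $r_w$. So it has a point whose distance from $z_w$ is within $r_w$ of $20i(w)r_w$. This point lies in $B_u$ for one of the vertices $u$ above, and $\gamma\not\subset2B_u$. Hence $\sum_\gamma\rho_w\ge1$.

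By (3), the function $\rho=2\sum_t\sum_{w\in E_t}\sigma(w)\rho_w$ is therefore admissible for $\mathcal P(v,j)$. The supports of the $\rho_w$ with $w\in E_t$ have overlap $\lesssim t+1$. Thus
$$\|\rho\|_q\lesssim\varepsilon\sum_{t\ge0}2^{-t}(t+1)\big(2^{tp}M^*\big)^{1/q}\lesssim\varepsilon\,(M^*)^{1/q},$$
because $p<q$. The constants do not depend on $v,j,J,\varepsilon$. For small $\varepsilon$ this proves (2). ∎

## 4. Tracing a random set in the cone

**Lemma 3.** *Let $v_0\in V$, $m\in\mathbb N$ and $0<\tau<1$. Let $K\subset4B_{v_0}$ be a random nonempty compact $4\cdot2^{-m}$-connected set. Put*
$$H=\{v:\ |v_0|\le|v|\le m,\ \ \mathbb P(K\cap17B_v\ne\emptyset)>\tau\},$$
*and assume $\#H\le m-|v_0|-2$. Then there are deterministic integers $k(\xi)\in[|v_0|,m]$, for $\xi\in4B_{v_0}$, such that:*

1. *$v_k(\xi)\in H$ for $|v_0|\le k\le k(\xi)$.*
2. *$\mathbb P(K\cap B(\xi,2^{3-k})\ne\emptyset)\le\tau$ for $k\ge k(\xi)$. In particular $f_K(v_k(\xi))\le\tau$ for these $k$.*
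3. *The set $\operatorname{tr}K=\{v_{k(\xi)}(\xi):\xi\in K\}$ spans a connected subgraph of $X$.*

*In particular $\operatorname{tr}K\subset H$, and $\mathbb P(w\in\operatorname{tr}K)\le\tau$ for every $w$.*

*Proof.* Let $k(\xi)$ be the least $k\ge|v_0|$ with $\mathbb P(K\cap B(\xi,2^{3-k})\ne\emptyset)\le\tau$, or $\infty$ if there is none. Item 2 is immediate.

For $|v_0|\le k\le\min\{k(\xi),m\}$, the ball $B(\xi,2^{4-k})\subset17B_{v_k(\xi)}$ is hit with probability greater than $\tau$. For $k>|v_0|$ this follows from minimality, and for $k=|v_0|$ the ball contains $K$. So $v_k(\xi)\in H$. The bound on $\#H$ now forces $k(\xi)\le m-3$, and item 1 follows.

Suppose $d(\xi,\xi')\le4\cdot2^{-m}$. Then $B(\xi',2^{2-k(\xi)})\subset B(\xi,2^{3-k(\xi)})$, so $k(\xi')\le k(\xi)+1$. By symmetry the two levels differ by at most one. The corresponding vertices $w,w'$ satisfy
$$d(z_w,z_{w'})\le r_w+r_{w'}+4\cdot2^{-m}\le2(r_w+r_{w'}).$$
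So they are equal or adjacent, which gives item 3. ∎

By (1) and Markov's inequality, for each fixed $s\ge1$,
$$\#H\lesssim\tau^{-s}\sum_{|v_0|\le|v|\le m}f_K(v)^s.\tag{4}$$

## 5. Changing the base point at random

Let $G$ be a non-elementary hyperbolic group, with identity $e$ and word length $|\cdot|$. Give $Z=\partial G$ an Ahlfors regular metric $d$ quasisymmetric to a visual metric. Visual metrics are themselves Ahlfors regular [Co]. There is a quasi-isometry $\psi:X\to G$ inducing the identity on the boundary [BS, BP].

We use three standard consequences of hyperbolicity and the Morse lemma.

**(G1)** The sequence $(\psi(v_k(\xi)))_k$ is at bounded Hausdorff distance from any ray $[e,\xi)$. Its part with $k\le n$ is at bounded Hausdorff distance from any geodesic $[e,\psi(v_n(\xi))]$.

**(G2)** A positive lower bound on $d(\xi,\eta)$ gives an upper bound on the distance from $e$ to any geodesic line $(\xi,\eta)$, and conversely.

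**(G3)** Fix $\Delta$, and call $(x,y)\in G^2$ *aligned* if $|xy|\ge|x|+|y|-\Delta$. Then $x$ is at bounded distance from $[e,xy]$. So each $g$ has $\lesssim1+\ell$ aligned factorisations $g=xy$ with $|x|\le\ell$.

For compact $K\subset\partial G$, let $C_R(K)\subset G$ be the closed $R$-neighbourhood of the union of all rays from $e$ to $K$. For random $K$ and fixed $R\ge0$, $s\ge1$, (G1) and bounded degree give
$$\sum_{g\in G}\mathbb P(g\in C_R(K))^s\asymp\sum_{v\in V}f_K(v)^s.\tag{5}$$
In particular, finiteness of the right side does not depend on $d$.

**Lemma 4.** *If $1<p<\operatorname{Confdim}\partial G$, there is a random continuum $K\subset\partial G$, with diameter bounded below by a positive constant, such that $f_K\in\ell^{p'}(V)$.*

*Proof.* By (5) and compactness we may take $d$ visual. Then $Z$ is approximately self-similar [BoK, §3]: each ball $B(z,r)$ with $r\le\operatorname{diam}Z$, equipped with the metric $d/r$, has a uniformly bi-Lipschitz embedding into $Z$.

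For each $J$, take $v$ and the random set from Proposition 1. Let $K_J$ be its image under such an embedding of $4B_v$. If $4r_v>\operatorname{diam}Z$, use the identity instead. Then $K_J$ is $C2^{-J}$-connected and has diameter at least $c>0$. Comparing level $k$ with level $|v|+k$ by doubling gives
$$\sum_{|w|\le J}f_{K_J}(w)^{p'}\le C.$$

The nonempty compact subsets of $Z$ form a compact space in the Hausdorff metric. So a subsequence of $K_J$ converges in law to some $K$. Almost surely $K$ is connected and has diameter at least $c$. Meeting the open ball $B_w$ is an open condition, so $f_K(w)\le\liminf f_{K_J}(w)$ along the subsequence. Fatou's lemma finishes the proof. ∎

The next proposition is the main step towards Theorem A.

**Proposition 5.** *Let $1<p<\operatorname{Confdim}\partial G<q$, and suppose $d$ is Ahlfors $q$-regular. Let $n\ge1$ and $L=2^n$. There are a random continuum $K^*$, random points $\alpha_1,\alpha_2\in K^*$, a random vertex $a_i$ on the vertical ray of each $\alpha_i$, and an event $\Omega$ with $\mathbb P(\Omega)\ge1/2$, such that:*

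1. *Each $a_i$ lies in a deterministic set $A_i$ of $\lesssim L^q$ vertices, all of level $\lesssim n$.*
2. *$\mathbb P(\Omega,\ a_1=x,\ a_2=y)\lesssim n^{p-1}L^{-2p}$ for all $x,y$.*
3. *$\|f_{K^*}\|_{p'}^{p'}\lesssim n^{p'}L^{(q-p)/(p-1)}$.*

*Proof.* We use the following sampling rule. Let $E$ be a continuum of diameter at least $2c$, and let $\eta\in E$. Choose a number uniformly in $[c/2,c]$, and then a point $\xi\in E$ at exactly that distance from $\eta$. Then
$$d(\xi,\eta)\ge c/2,\qquad\mathbb P(\xi\in B_v)\le4r_v/c.\tag{6}$$

**Construction.** Take $K$ from Lemma 4 and choose $\xi_0\in K$. Sample $\xi_1\in K$ by the rule, relative to $\xi_0$. Put
$$s=\psi(v_n(\xi_1)),\qquad K^*=s^{-1}K,\qquad\alpha_1=s^{-1}\xi_0.$$

In this proof, "near" means within a distance bounded independently of $n$ and of the random choices. By (G1) and (G2), the line $(\xi_0,\xi_1)$ passes near $e$ and near $s$, and the ray $[s,\xi_0)$ passes near $e$. Translate by $s^{-1}$. We find that $\operatorname{diam}K^*$ is bounded below, by (G2), and that $s^{-1}$ is near $[e,\alpha_1)$.

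Sample $\alpha_2\in K^*$ by the rule, relative to $\alpha_1$, with fresh randomness. Put
$$a_2=v_n(\alpha_2),\qquad t=\psi(a_2).$$
Let $a_1$ be a vertex on the vertical ray of $\alpha_1$ with $\psi(a_1)$ near $s^{-1}$.

Both $s$ and $t$ lie in $\psi(V_n)$. This set has $\lesssim L^q$ elements, all of word length $\lesssim n$. Item 1 follows.

The line $(\alpha_1,\alpha_2)$ passes near $e$, and hence so does $[s^{-1},t]$. So $(s,t)$ is aligned, once $\Delta$ is a large enough constant.

By thinness of triangles, any ray from $s$ to a point $\zeta\in K$ lies near $[e,s]\cup[e,\zeta)$. Also $[e,s]$ lies near $[e,\xi_1)$. So for a constant $R$,
$$s\,C_0(K^*)\subset C_R(K)\qquad\text{and}\qquad st\in C_R(K).\tag{7}$$
Put $F(g)=\mathbb P(g\in C_R(K))$. By (5), $F$ is an element of $\ell^{p'}(G)$ that does not depend on $n$.

**Proof of item 2.** Applying (6) twice gives $\mathbb P(s=x,t=y\mid K)\lesssim L^{-2}$. By (7),
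$$\mathbb P(s=x,\ t=y)\lesssim L^{-2}F(xy).$$
The left side vanishes unless $(x,y)$ is aligned and $|x|\lesssim n$. So (G3) gives, for $\theta>0$,
$$\mathbb P(F(st)>\theta)\lesssim nL^{-2}\sum_{g:\,F(g)>\theta}F(g)\lesssim nL^{-2}\theta^{-1/(p-1)}.$$

Take $\theta=(CnL^{-2})^{p-1}$ with $C$ large, and set $\Omega=\{F(st)\le\theta\}$. Then $\mathbb P(\Omega)\ge1/2$, and
$$\mathbb P(\Omega,\ s=x,\ t=y)\lesssim n^{p-1}L^{-2p}.$$
Each value of $(a_1,a_2)$ is compatible with boundedly many values of $(s,t)$. Item 2 follows.

**Proof of item 3.** Fix a geodesic $[e,x]$ for every $x\in G$. By (G1) and (6),
$$\mathbb P(y\in[e,s]\mid K)\le\omega(y):=C\sum\{r_v:\ |v|\le n,\ \operatorname{dist}(\psi(v),y)\le C\}.$$
The function $\omega$ is supported where $|y|\lesssim n$. Since $\#V_k\lesssim2^{qk}$,
$$\|\omega\|_p^p\lesssim\sum_{k\le n}2^{(q-p)k}\lesssim L^{q-p}.\tag{8}$$

For $u,z\in G$ define
$$\Phi(u,z)=\mathbb P\big(su\in[e,s],\ (su,z)\text{ is aligned},\ suz\in C_R(K)\big).$$
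It vanishes unless $|u|\lesssim n$.

Suppose $g\in C_0(K^*)$. Choose a vertex $y\in[e,s]$ near all three sides of the triangle with vertices $e,s,sg$. Put $u=s^{-1}y$ and $z=y^{-1}sg$. Then $g=uz$, and $yz=sg\in C_R(K)$ by (7). Both $(u,z)$ and $(y,z)$ are aligned, provided $\Delta$ was chosen large in terms of the hyperbolicity constant. Therefore
$$\mathbb P(g\in C_0(K^*))\le\sum_{\substack{uz=g\\(u,z)\text{ aligned}}}\Phi(u,z).$$
By (G3) this sum has $\lesssim n$ nonzero terms. Using (5) and Hölder's inequality,
$$\|f_{K^*}\|_{p'}^{p'}\lesssim n^{p'-1}\sum_{u,z}\Phi(u,z)^{p'}\le n^{p'-1}\sum_z\Big(\sum_u\Phi(u,z)\Big)^{p'}.\tag{9}$$

Write the inner sum as an expectation and substitute $y=su$. The event $yz\in C_R(K)$ depends only on $K$, so
$$\sum_u\Phi(u,z)=\sum_{y:\,(y,z)\text{ aligned}}\mathbb P\big(y\in[e,s],\ yz\in C_R(K)\big)\le\sum_{y:\,(y,z)\text{ aligned}}\omega(y)F(yz).$$
Hölder's inequality and (G3) now give
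$$\sum_z\Big(\sum_u\Phi(u,z)\Big)^{p'}\le\|\omega\|_p^{p'}\sum_{\substack{(y,z)\text{ aligned}\\ |y|\le Cn}}F(yz)^{p'}\lesssim n\,\|\omega\|_p^{p'}\,\|F\|_{p'}^{p'}.$$
Together with (8) and (9), this proves item 3. ∎

## 6. Proofs of Theorem A and Corollary B

**Lemma 6.** *Let $\Gamma\subset X$ be a subgraph with at most $N$ vertices, $A$ a set of its vertices, and $\theta>0$. There is a vertex set $S$ with*
$$\#S\le\theta^{-1}(1+\log_2N)\operatorname{sep}_X(N)$$
*such that each component of $\Gamma\setminus S$ contains at most $\theta\,\#A$ points of $A$.*

*Proof.* Call a component heavy if it contains more than $\theta\,\#A$ points of $A$. At any time there are at most $1/\theta$ heavy components. In each round, cut every heavy component into pieces with at most half as many vertices, deleting at most $\operatorname{sep}_X(N)$ vertices from each. After $j$ rounds every heavy component has at most $2^{-j}N$ vertices. So none survives $1+\lfloor\log_2N\rfloor$ rounds. ∎

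*Proof of Theorem A.* Since $G$ is not virtually free, $Q\ge1$. The upper bounds follow from (P1) and (P2). By (P1), all the lower bounds follow once we show, for $Q>1$, that
$$\liminf_{r\to\infty}\frac{\log\operatorname{sep}_G(r)}{\log r}\ge1-\frac1Q.\tag{10}$$

Choose $1<p<Q<q$ and put
$$\kappa=\frac{p(2p-q)+q-p}{p-1}.$$
As $p,q\to Q$ we have $\kappa\to Q^2/(Q-1)>Q$. So we may assume $\kappa\ge q$ and $4p>3q$.

Choose an Ahlfors $q$-regular metric on $\partial G$ quasisymmetric to a visual metric. One exists by the definition of $Q$, after raising a metric to a power at most $1$. Apply Proposition 5 and set $\tau=L^{q-2p}<1$.

**The graph.** Apply Lemma 3 to $K^*$, with $v_0$ the vertex of level $0$. By (4) and Proposition 5(3), we have $\#H\lesssim n^{p'}L^\kappa$ independently of $m$. So the hypothesis of the lemma holds for large $m$.

Let $U$ be the set of vertices $w$ for which some $x\in A_1\cup A_2$ has $|w|\le|x|$ and $B_w\cap B_x\ne\emptyset$. By doubling, $\#U\lesssim nL^q$. The subgraph $\Gamma$ spanned by $H\cup U$ therefore has at most
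$$N_n=\lceil Cn^{p'}L^\kappa\rceil$$
vertices.

Let $W$ be the union of $\operatorname{tr}K^*$ and, for $i=1,2$, the segment of the vertical ray of $\alpha_i$ between levels $|a_i|$ and $k(\alpha_i)$. This segment lies in $H$ if $|a_i|\le k(\alpha_i)$, and in $U$ otherwise. So $W$ is a random connected subset of $\Gamma$ containing $a_1$ and $a_2$.

**Congestion.** We claim that for every vertex $w$,
$$\mathbb P(\Omega,\ w\in W)\lesssim n^p\tau.\tag{11}$$
The ball of each vertex of $W$ meets $K^*$. So (11) holds if $f_{K^*}(w)\le\tau$.

Suppose $f_{K^*}(w)>\tau$. By Lemma 3(2), $w\in W$ forces $w=v_k(\alpha_i)$ for some $i$ and some $k$ with $|a_i|\le k<k(\alpha_i)$. In particular $|a_i|\le|w|$ and $B_{a_i}$ meets $B_w$. Only $\lesssim n$ vertices $x\in A_i$ have these two properties. By Proposition 5(1,2), each satisfies $\mathbb P(\Omega,a_i=x)\lesssim n^{p-1}\tau$. This proves (11).

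**Cutting.** Apply Lemma 6 to $\Gamma$ and $A_1$, with $\theta=c\,n^{1-p}L^{2p-2q}$, to get a set $S$. At most $\theta\,\#A_1\,\#A_2$ pairs in $A_1\times A_2$ lie in a common component of $\Gamma\setminus S$. If $W$ misses $S$, then $(a_1,a_2)$ is such a pair. For small $c$, Proposition 5(1,2) therefore gives
$$\mathbb P(\Omega,\ W\cap S=\emptyset)\le\tfrac14.$$
Hence $\mathbb P(\Omega,W\cap S\ne\emptyset)\ge1/4$, and (11) gives $\#S\gtrsim n^{-p}\tau^{-1}$. Comparing with Lemma 6,
$$\operatorname{sep}_X(N_n)\gtrsim\theta\,n^{-p-1}\tau^{-1}\asymp n^{-2p}L^{4p-3q}.$$

This holds for every $n$, and $N_{n+1}\lesssim N_n$. Since $X$ is quasi-isometric to $G$, the left side of (10) is at least $(4p-3q)/\kappa$. Letting $p,q\to Q$ proves (10). ∎

*Proof of Corollary B.* We may assume that $G$ is not virtually free. Then it contains a quasi-isometrically embedded hyperbolic plane [BK2], so its separation profile is unbounded [BST]. Thus $H$ is not virtually free either. Now apply Theorem A to $\operatorname{sep}_G\preceq\operatorname{sep}_H$. ∎

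## 7. Proof of Theorem C

By (P2) it suffices to prove the lower bound. Let $Z$ be Ahlfors $D$-regular, and fix $1\le p<s<Q$. For large $n$ put
$$L=2^n,\qquad\tau=L^{-\beta},\qquad\beta=\frac{2D+1}{1-s'/p'},$$
where $p'=\infty$ if $p=1$.

Take $v_0$ and $K$ from Proposition 1 with exponent $s$, and put $m=|v_0|+J$. By (4), the set $H$ of Lemma 3 satisfies $\#H\lesssim\tau^{-s'}$ independently of $J$. Fix $J\ge n+10$ so large that Lemma 3 applies. Put $k=|v_0|+n$ and $r=2^{-k}$.

**Step 1: many pairwise linked balls.** Let $M\lesssim L^D$ be the number of balls of level $k$ that meet $4B_{v_0}$. Call a pair of them rare if $K$ meets both with probability less than $1/(2M^2)$. By the union bound, some value $K_0$ of $K$ does not meet both balls of any rare pair.

The set $K_0$ is $r$-connected and has diameter at least $Lr/2$. Put $\ell=\lfloor L/40\rfloor$. We can find $x_0,\dots,x_\ell\in K_0$ with $|d(x_0,x_i)-20ir|\le r$. Put $u_i=v_k(x_i)$ for $1\le i\le\ell$. The centres $z_{u_i}$ are $16r$-separated. Each event
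$$E_{ij}=\{K\text{ meets }B_{u_i}\text{ and }B_{u_j}\}$$
has probability $\gtrsim L^{-2D}$, which exceeds $\tau$ for large $n$. The sets
$$T_i=\{v:\ |v|\ge k,\ B_v\cap3B_{u_i}\ne\emptyset\}$$
are pairwise disjoint.

**Step 2: random connections.** Fix $i\ne j$ and condition on $E_{ij}$. The set $H$ and the levels $k(\xi)$ remain those of the unconditioned law.

Choose $t$ uniformly in $[r,2r]$, and then $\xi_i\in K$ with $|d(\xi_i,z_{u_i})-t|\le4\cdot2^{-m}$. Then $\xi_i\in3B_{u_i}$, and
$$\mathbb P(\xi_i\in B_v\mid E_{ij})\lesssim r_v/r\qquad\text{for }|v|\le m.$$
Since $B(\xi_i,8r)\supset B_{u_i}$, Lemma 3(2) gives $k(\xi_i)>k$. So
$$R_i=\{u_i\}\cup\{v_l(\xi_i):k\le l\le k(\xi_i)\}$$
is a connected subset of $H\cap T_i$.

On level $k+l$, the function $v\mapsto\mathbb P(v\in R_i\mid E_{ij})$ has sum at most $2$ and maximum $\lesssim2^{-l}$. Its $\ell^{p'}$ norm is therefore bounded. Define $R_j$ in the same way. By Lemma 3,
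$$\|\mathbb P(\,\cdot\in\operatorname{tr}K\mid E_{ij})\|_{p'}\lesssim L^{2D}\tau\,(\#H)^{1/p'}\lesssim L^{-1}.$$

The set $W_{ij}=R_i\cup\operatorname{tr}K\cup R_j\subset H$ is connected and contains $u_i$ and $u_j$. So all these sets lie in a single component $H_0$ of $H$.

**Step 3: the Poincaré inequality.** Fix an integer $\lambda>(p+1)\beta s'$ and put $N=L^\lambda$. Then $N\ge(\#H)^{p+1}$ for large $n$.

By Ahlfors regularity, $T_i$ has $\gtrsim2^{Dl}$ vertices of level $k+l$. Each is joined to $u_i$ inside $T_i$ by a path of length at most $l+2$, following a vertical ray. Let $Y_i$ consist of $N$ vertices nearest to $u_i$ in the graph spanned by $T_i$. Then $Y_i$ is connected, with radius $\lesssim n$ about $u_i$.

Let $\Gamma$ be spanned by $H_0\cup Y_1\cup\dots\cup Y_\ell$, so that $\#\Gamma\asymp LN$. Given $\varphi:\Gamma\to\mathbb R$, put $g=\|\nabla\varphi\|_p$, and let $g_i$ be the $\ell^p$ norm of $\nabla\varphi$ on $T_i\cap\Gamma$. Then $\sum_ig_i^p\le g^p$.

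We have $|\varphi(u_i)-\varphi(u_j)|\le\sum_{W_{ij}}\nabla\varphi$. Taking conditional expectations and using Step 2 with Hölder's inequality,
$$|\varphi(u_i)-\varphi(u_j)|\lesssim g_i+g_j+g/L.$$
Choose $j$ with $g_j^p\le g^p/\ell$. Then
$$|\varphi-\varphi(u_j)|\lesssim ng_i+\ell^{-1/p}g\ \text{ on }Y_i,\qquad|\varphi-\varphi(u_j)|\le\#H\cdot g\ \text{ on }H_0.$$
Summing $p$-th powers gives $\|\varphi-\varphi(u_j)\|_p^p\lesssim n^pNg^p$.

If $\sum\varphi=0$, then $\|\varphi\|_p\le2\|\varphi-c\|_p$ for every constant $c$. Hence $h^p(\Gamma)\gtrsim n^{-1}N^{-1/p}$, and
$$\#\Gamma\cdot h^p(\Gamma)\gtrsim(\#\Gamma)^{1-1/p}\,L^{1/p}/n,\qquad\#\Gamma\asymp L^{\lambda+1}.$$
This holds for all large $n$. The theorem follows with $\varepsilon=1/(2p(\lambda+1))$. ∎

## 8. Proof of Theorem D

Suppose $G$ acts geometrically on a geodesic space $Y$. Visual metrics on $\partial Y$ are Ahlfors regular [Co] and quasisymmetric to those on $\partial G$. So the equivariant conformal dimension is at least $Q=\operatorname{Confdim}\partial G$.

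Fix $q>Q$. We construct a weighted Cayley graph $Y$ whose boundary has a visual metric of dimension at most $q$.

Paths, distances and Gromov products $(x|y)_w$ refer to a fixed Cayley graph of $G$ unless stated otherwise. Fix an integer $\delta\ge1$ such that points of a geodesic triangle with the same image in the comparison tripod are within distance $\delta$.

**Step 1: a weight on one sphere.** Use the setting of §5, with an Ahlfors regular metric $d$ of dimension less than $q$. Let $\chi:G\to V$ be a quasi-inverse of $\psi$. Put $\rho_0(g)=r_{\chi(g)}$ and $\zeta(g)=z_{\chi(g)}$. Then:

- $\rho_0\in\ell^q(G)$;
- $g$ is at bounded distance from $[e,\zeta(g))$;
- $d(\zeta(g),\zeta(g'))\lesssim\rho_0(g)$ whenever $\operatorname{dist}(g,g')\le\delta$.

Let $P$ be a $\delta$-connected subset of the sphere $S_n=\{|g|=n\}$, containing points $g,g'$ with $(g|g')_e\le\delta$. For large $n$, hyperbolicity bounds $(\zeta(g)|\zeta(g'))_e$ from above. So $d(\zeta(g),\zeta(g'))\gtrsim1$, and hence $\sum_P\rho_0\gtrsim1$.

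Select points of $P$ greedily, in order of decreasing weight. This gives $P'\subset P$ with pairwise distances greater than $4\delta$ and
$$\sum_{w\in P'}\rho_0(w)\ge c_0,\tag{12}$$
where $c_0>0$ does not depend on $n$ or $P$.

For $g\in S_n$ put $\rho(g)=c_0^{-1}\max\{\rho_0(g),\rho_0(g^{-1})\}$. Fix $n>3\delta$ so large that (12) applies and $\sum_{S_n}\rho^q\le1/4$. Constants may now depend on $n$. Give the elements of $S_1$ a common small positive weight, so that $\sum_{S_1\cup S_n}\rho^q\le1/2$.

Let $Y$ be the Cayley graph for $S_1\cup S_n$, in which an edge labelled $g$ has length $-\log\rho(g)>0$. The group $G$ acts geometrically on $Y$. Put $\Theta(g)=\exp(-d_Y(e,g))$. Then
$$\Theta(gh)\ge\Theta(g)\Theta(h),\qquad\Theta\ge\rho\text{ on }S_n,\qquad\sum_{g\in G}\Theta(g)^q\le\sum_{k\ge0}2^{-k}<\infty.\tag{13}$$

**Step 2: a lower bound along paths.** Put $c_1=\min_{|g|\le n}\Theta(g)$. We claim that every path $\gamma$ from $x$ to $y$, and every $w$ with $(x|y)_w\le\delta$, satisfy
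$$\sum_{z\in\gamma}\Theta(w^{-1}z)\ge c_1.\tag{14}$$

We induct on the length of $\gamma$. By translation, assume $w=e$. If $\gamma$ meets $\{|g|\le n\}$, the claim is immediate.

Otherwise, for $z\in\gamma$ let $\pi(z)\in S_n$ lie on a fixed geodesic $[e,z]$. Consecutive vertices of $\gamma$ have projections within distance $\delta$. Also $(\pi x|\pi y)_e\le(x|y)_e\le\delta$. So $P=\pi(\gamma)$ has a subset $P'$ as in (12), and $\operatorname{diam}P\ge2n-2\delta>4\delta$.

For $u\in P'$, start at a vertex $x_u\in\gamma$ projecting to $u$. Follow $\gamma$, in a suitable direction, to the first vertex $y_u$ with $\operatorname{dist}(\pi y_u,u)>\delta$. This subpath $\gamma_u$ projects into the closed $2\delta$-ball about $u$. So the subpaths $\gamma_u$ are pairwise disjoint and strictly shorter than $\gamma$.

Since $\pi x_u$ and $\pi y_u$ are more than $\delta$ apart, we have $(x_u|y_u)_e<n$. Hence $u$ is within $\delta$ of $[x_u,y_u]$, and $(x_u|y_u)_u\le\delta$. By induction, (12) and (13),
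$$\sum_{z\in\gamma}\Theta(z)\ge\sum_{u\in P'}\Theta(u)\sum_{z\in\gamma_u}\Theta(u^{-1}z)\ge c_1\sum_{u\in P'}\rho(u)\ge c_1.$$
This proves (14).

**Step 3: the visual metric.** For $x,y\in G$, let $\varrho(x,y)$ be the infimum of $\sum_{z\in\gamma}\Theta(z)$ over paths $\gamma$ from $x$ to $y$, as in Floyd's construction. This function is symmetric and satisfies the triangle inequality. Write $\langle x|y\rangle$ for the Gromov product in $Y$ based at $e$.

A word geodesic $[x,y]$ is a uniform quasi-geodesic in the hyperbolic space $Y$. Let $w$ be a vertex on it that is $d_Y$-closest to $e$. By the Morse lemma,
$$d_Y(e,w)=\langle x|y\rangle+O(1),\qquad d_Y(e,z)\ge\langle x|y\rangle+\operatorname{dist}(w,z)/C-C\quad\text{for }z\in[x,y].$$
Summing along $[x,y]$ gives $\varrho(x,y)\lesssim\exp(-\langle x|y\rangle)$.

Conversely, $(x|y)_w=0$, so (13) and (14) give $\varrho(x,y)\ge c_1\Theta(w)$. Thus
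$$\varrho(x,y)\asymp\exp(-\langle x|y\rangle).$$

By this estimate and the triangle inequality, $\varrho(x_i,y_i)$ converges whenever $x_i\to\xi$ and $y_i\to\eta$ with $\xi,\eta\in\partial Y$. The limit depends only on $\xi,\eta$, and defines a visual metric on $\partial Y$ with parameter $1$. By [Co], its Hausdorff dimension is the critical exponent of the series $\sum_g\exp(-t\,d_Y(e,g))$. By (13) this exponent is at most $q$. ∎
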